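\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{noitemsep}
\setenumerate{label={\arabic*)}}

\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Br}{\mathrm{Br}_n}
\newcommand{\PBr}{\mathrm{PBr}_n}
\newcommand{\oBr}{\overline{\mathrm{Br}}_n}
\newcommand{\oPBr}{\overline{\mathrm{PBr}}_n}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\EMod}{\mathrm{Mod}^{\pm}_{n+1}}
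\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\KB}[1]{\llbracket #1\rrbracket}

\begin{document}
\title{Rigidity of Link Surgery via Annular Cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed 4--manifolds $X_\beta$ by Fintushel--Stern surgery on the link formed by a closed braid $\widehat\beta$, on at least four strands, and its axis. As $\beta$ runs through a coset of the commutator subgroup of the pure braid group, these manifolds stay homeomorphic. We prove that the diffeomorphism type of $X_\beta$ determines the exterior of the link and, for a suitable coset, the link itself. There is a parallel family of closed symplectic manifolds. More generally, the monodromy of a surface braided over a base of positive genus remains a smooth invariant after blow-ups that erase it from the fundamental group.

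The proof refines the quantum trace of Beliakova, Putyra, and Wehrli. We assign to an annular cobordism in a blow-up a direct summand of the Khovanov complex of its cross-section, and use it to attach a braid to a diffeomorphism. No gauge theory is involved.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection*{Background and Overview}

Link surgery, introduced by Fintushel and Stern \cite{FS1}, turns a link $L\subset S^3$ with exterior $E(L)$ into a closed 4--manifold
\[
 \big(S^1\times E(L)\big)\cup Q,
\]
where $Q$ is a 4--manifold bounded by 3--tori. When $Q$ kills enough of the link group, the homeomorphism type hardly depends on $L$, whereas the Seiberg--Witten invariant records the Alexander polynomial. Fintushel and Stern conjectured that much more survives: for knot surgery on the K3 surface, the smooth structure should determine the knot (one has to allow for mirror images). Finite covers reveal somewhat more than the Alexander polynomial \cite{FS3}, but we know of no earlier method that recovers a link from the smooth structure once its group has been killed.

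Khovanov homology suggests a different route. Beliakova, Putyra, and Wehrli \cite{BPW} evaluate an annular cobordism by cutting it open and taking a quantum trace. This assigns the Jones polynomial to $S^1\times L$, and it gives an action of braids $\beta$ through the cobordisms $S^1\times\beta$ \cite[Sections 7.1--7.2]{BPW}. The circle direction is essential here. For comparison, the ordinary Khovanov maps are insensitive to rim surgery \cite{RZ}.

In this paper we replace the trace with the object on which it is supported. This object turns out to be rigid enough to recover a braid from a closed 4--manifold.

\subsection*{Link Surgery on Braids}

Let $\Br$ be the braid group, $\PBr$ the pure braid group, and $\oBr$, $\oPBr$ their quotients by the center. The latter are subgroups of finite index in $\EMod$, the extended mapping class group of the sphere with $n+1$ punctures. For $\beta\in\Br$ write $L_\beta$ for the union of the closure $\widehat\beta$ and the braid axis.

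\begin{itheorem}\label{thm:A}
Let $n\geq4$ and let $\mathcal B\subset\Br$ be a coset of $[\PBr,\PBr]$. There is a compact 4--manifold $Q$ for which the closed link surgery manifolds
\[
 X_\beta=\big(S^1\times E(L_\beta)\big)\cup Q,\qquad \beta\in\mathcal B,
\]
have the following properties.
\begin{enumerate}
\item They are all homeomorphic.
\item If $X_\beta$ and $X_{\beta'}$ are diffeomorphic, then $\beta'$ is conjugate to $\beta^{\pm1}$ in $\EMod$. In particular, $E(L_\beta)$ and $E(L_{\beta'})$ are diffeomorphic.
\item If moreover $\mathcal B$ contains $\sigma_1\cdots\sigma_{n-1}$, then $L_\beta$ and $L_{\beta'}$ are isotopic as ordered unoriented links. In particular, $X_\beta$ determines the knot $\widehat\beta$.
\end{enumerate}
For every $g\geq2$ there is also a family $\{X_\beta\}_{\beta\in\mathcal B}$ of closed symplectic Lefschetz fibrations over a surface of genus $g$ with these three properties.
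\end{itheorem}

Thus the group of $L_\beta$, its hyperbolic volume, and the dilatation of $\beta$ become invariants of smooth structures on a single closed topological manifold. The Alexander polynomial sees much less. In case 3) it is constant on cosets of the kernel of the Burau representation, which is nontrivial for $n\geq5$ \cite{Bi}.

Our manifolds have infinite fundamental group, and the proof uses this. We make no claim about the original conjecture for the K3 surface.

\subsection*{Monodromy as a Smooth Invariant}

Let $B$ be a closed oriented surface of positive genus and $\Gamma=\pi_1(B)$. A homomorphism $\rho\colon\Gamma\to\Br$ is induced by a map from $B$ to the configuration space of the disk, the graph of which is a \emph{braided surface} $S_\rho\subset B\times D^2$. The tori $S^1\times\widehat\beta$ studied in \cite{FS2} are examples. Blow up the $2n$ points of $S_\rho$ that lie over two chosen points of $B$, and let $Z_\rho$ be the exterior of the proper transform. The exceptional spheres kill the meridians, so that $\pi_1(Z_\rho)=\Gamma$ for every $\rho$. A closed manifold $X_\rho$ is obtained by attaching to $Z_\rho$ certain \emph{caps}, see Section~\ref{sec:caps}.

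\begin{itheorem}\label{thm:B}
Let $n\geq4$ and $\rho,\rho'\colon\Gamma\to\Br$. Suppose that the interiors of $Z_\rho$ and $Z_{\rho'}$ are diffeomorphic, or that $X_\rho$ and $X_{\rho'}$ are diffeomorphic for some choices of caps. Then there is an automorphism $\phi$ of $\Gamma$ such that $\rho$ and $\rho'\circ\phi$ are conjugate as homomorphisms to $\EMod$.
\end{itheorem}

In particular, $\rho$ is determined in this sense by the smooth type of the proper transform of the closed surface $S_\rho\cup(B\times\{\infty\})$ in $(B\times S^2)\#2n\CPb$.

\subsection*{Braids via Annular Cobordisms}

Fix real points $\mathbf p=\{p_1<\dots<p_n\}$ inside the unit disk $D^2\subset\C$ and a collar $U$ of $\partial D^2$ that misses them. Let $\cM$ be the blow-up of $\R^2\times D^2$ at a closed discrete set of points outside $\R^2\times U$, and let $\cT=T_1\cup\dots\cup T_n$ be the proper transform of $\R^2\times\mathbf p$. Denote by $\cG$ the group of diffeomorphisms of $\cM$ that preserve the oriented surface $\cT$ and restrict on $\R^2\times U$ to $v\times\id$ for some orientation preserving diffeomorphism $v$ of $\R^2$.

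\begin{itheorem}\label{thm:C}
For $n\geq4$ there is a homomorphism $\br\colon\cG\to\oBr$, constant along isotopies in $\cG$. If $f\in\cG$ lifts a fiber preserving diffeomorphism of $\R^2\times D^2$, then $\br(f)$ is the mapping class induced on the fiber $(D^2,\mathbf p)$.
\end{itheorem}

Without blow-ups one could read the braid from the fundamental group of $\cM\setminus\cT$. In our applications this complement is simply connected.

The construction uses the Khovanov maps of Ren and Willis for surfaces in blown-up balls \cite{RW}. Their invariance under diffeomorphisms was used by Nahm \cite{Na} to detect exotic Mazur manifolds. We apply these maps to an annular cobordism that has been cut open, and pass to the eventual image of the resulting endomorphism. Related limits of cobordism maps appear in the work of Levine and Ruberman \cite{LR} and of Teng \cite{Te}.

\subsection*{Strategy for the Proof of Theorem~\ref{thm:A}}

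Restrict $\cT$ to a large disk in $\R^2$, bend its edge into the collar, and apply $f\in\cG$. The result is an annular cobordism. Its eventual image $\Phi(f)$ is multiplicative in $f$, and therefore is an invertible complex of flat tangles. In the next-to-top weight of the Chen--Khovanov functor such a complex permutes spherical objects. These correspond to arcs in the disk, and so we obtain a braid.

A diffeomorphism $X_\rho\to X_{\rho'}$ need not preserve $Z_\rho$, so Theorem~\ref{thm:C} does not apply to it. Instead, we use it to embed the exterior of $S_\rho$ into a blow-up of the exterior of $S_{\rho'}$. Pure braids act fiberwise on the first exterior, and these diffeomorphisms extend by the identity. Applying $\br$ to them gives an endomorphism of $\oPBr$ that intertwines $\rho$ with $\rho'$.

It remains to show that this endomorphism does not degenerate. Lee's deformation shows that it preserves, up to sign, the total linking number of each strand. Together with the classification of Gaudin subalgebras this forces injectivity, and injections are geometric by a theorem of Bell and Margalit. The homeomorphisms come from the classification of 4--manifolds with infinite cyclic fundamental group.

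\subsection*{Outline}

Section~\ref{sec:annular} introduces the eventual image of an annular cobordism. In Section~\ref{sec:braids} we prove Theorem~\ref{thm:C} and compute linking numbers of $\br(f)$. Section~\ref{sec:rigidity} contains the rigidity statement for embedded bundles. Closed manifolds are constructed in Section~\ref{sec:closed}, where Theorem~\ref{thm:B} is proven, and Theorem~\ref{thm:A} is deduced in Section~\ref{sec:surgery}. The results that we quote on link homology and braid groups are stated in the Appendix.

\subsection*{Basic conventions and notation}

Throughout $n\geq4$, and link homology has complex coefficients. Manifolds are smooth and oriented. A blow-up is performed in local complex coordinates in which any given surface through the point is a line. We write $x\doteq y$ when $x$ and $y$ differ by a nonzero scalar. Morphisms of complexes are homogeneous of any bidegree, and complexes are compared up to an overall shift of both gradings, except where degrees are computed in Section~\ref{sec:linking}. The disk of radius $r$ in $\R^2$ is denoted by $\Delta_r$.

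\section{Annular cobordisms in blow-ups}\label{sec:annular}

We first show that the evaluation of surfaces in a blown-up ball is local with respect to \emph{every} embedded blown-up ball. This leads to an invariant of annular cobordisms. Fillings and skein lasagna modules $\cS$ are recalled in Appendix~\ref{app:lasagna}.

\subsection{Evaluation of fillings}

A \emph{blown-up ball} is an oriented manifold $N$ diffeomorphic to $B^4\#m\CPb$. No diffeomorphism is chosen. We put $\widehat N=N\cup B^4$. An \emph{exceptional class} is a homology class of square $-1$. In this section and the next, these are the classes of the exceptional spheres and their negatives, and they are permuted by diffeomorphisms. A filling, or its homology class, is \emph{small} if its intersection number with every exceptional class is $0$ or $\pm1$.

Say that a bigraded vector space is \emph{connected} if it is one-dimensional in bidegree $(0,0)$, and all other bidegrees $(h,j)$ in its support satisfy $h<0$, or $h=0$ and $j>0$. A tensor product of connected spaces is connected. Conversely, if $V\otimes W$ and $W$ are connected, then so is $V$.

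By Appendix~\ref{app:lasagna}, the space $\cS(\widehat N;\alpha)$ is connected for a small class $\alpha$. Let $\epsilon$ be the projection to its part of bidegree $(0,0)$, identified with $\C$. Following \cite{RW}, define the \emph{evaluation}
\begin{equation}
 \ev\colon\ \cS(N;L;\alpha)\cong\Kh(L)\otimes\cS(\widehat N;\alpha)
 \xrightarrow{\ \id\otimes\epsilon\ }\Kh(L).
\end{equation}
The first isomorphism uses only a collar of $\partial N$. Hence $\ev$ is intrinsic up to a nonzero scalar.

\begin{lemma}[Locality]\label{lem:local}
Let $N_0$ be a blown-up ball embedded in the interior of a blown-up ball $N$. Suppose that small fillings $F$ and $F'$ agree outside $N_0$ and restrict to fillings of $N_0$ with $\ev(F\cap N_0)\doteq\ev(F'\cap N_0)$. Then $\ev(F)\doteq\ev(F')$.
\end{lemma}
\begin{proof}
Let $N'$ be obtained from $N$ by replacing $N_0$ with a ball, so that $\widehat N=\widehat N'\#\widehat N_0$. We do not know that $N'$ is standard. Write the class of $F$ as $\alpha=\alpha'+\alpha_0$. In the decomposition
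\[
 \cS(\widehat N;\alpha)\cong\cS(\widehat N';\alpha')\otimes\cS(\widehat N_0;\alpha_0)
\]
the left side and the second factor are connected. Thus the first factor is connected too, and $\epsilon\doteq\epsilon'\otimes\epsilon_0$. In particular, $\ev$ is defined for fillings of $N'$ in the class $\alpha'$.

Expand $F\cap N_0=\sum x_i\otimes y_i$ with $x_i\in\Kh(F\cap\partial N_0)$ and $y_i\in\cS(\widehat N_0;\alpha_0)$. Let $F(x)$ be the filling of $N'$ that agrees with $F$ outside the new ball and has there a coupon labeled $x$. Then $F=\sum F(x_i)\otimes y_i$, so that
\[
 \ev(F)\doteq\ev(F(x))\qquad\text{for}\quad x=\sum\epsilon_0(y_i)x_i=\ev(F\cap N_0).
\]
The same formula holds for $F'$, with the same class $\alpha'$.
\end{proof}

We may take $F'\cap N_0$ to be a single coupon. It follows that evaluation is compatible with gluing blown-up balls along 3--balls in their boundaries.

\begin{lemma}\label{lem:blowup}
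The evaluation does not change, up to a nonzero scalar, when a point is blown up and the filling is replaced with its proper transform. A small filling formed by $k$ fibers of the disk bundle $B^4\#\CPb\to S^2$ evaluates to a generator $z_k$ of the line $\Kh^{0,k}(H_k)$, where $H_k$ is its boundary.
\end{lemma}
\begin{proof}
A blow-up away from the filling tensors it with the empty filling, on which $\epsilon$ is nonzero. A blow-up on the filling forms its connected sum with a projective line. Cutting the neck gives two terms. The undotted line has bidegree $(0,2)$ and is killed by $\epsilon$, whereas $\epsilon$ is nonzero on the dotted line. This proves the first claim.

The $k$ fibers have bidegree $(0,k)$. The pairing of their evaluation with the class $y_k$ from Appendix~\ref{app:lasagna} is the value of $\epsilon$ on the fibers capped with $y_k$, which is nonzero.
\end{proof}

\subsection{The eventual image}

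Let $w$ be an endomorphism of a complex $C$ of flat tangles, see Appendix~\ref{app:tangles}. By Fitting's Lemma, $C$ is the sum of a part $C^w$ on which $w$ is invertible and a part on which it is nilpotent. We call $C^w$ the \emph{eventual image} of $w$. It does not change when $w$ is rescaled or raised to a positive power, and it is compatible with additive functors and tensor products. Moreover,
\begin{equation}\label{eq:cyclic}
 C^{vu}\cong (C')^{uv}\qquad\text{for } u\colon C\to C' \text{ and } v\colon C'\to C.
\end{equation}

An \emph{annular cobordism} is a small filling $F$ of a blow-up of $S^1\times I\times D^2$, the boundary of which is the product of $S^1$ with a finite subset of $\partial I\times D^2$. Cut it along a generic slice $\{t\}\times I\times D^2$. The cross-section is a tangle $L$, and evaluating the opened filling gives an endomorphism $w$ of the Khovanov bracket $\KB L$. We set
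\begin{equation}
 [F]:=\KB L^{\,w}.
\end{equation}
It does not depend on $t$ by \eqref{eq:cyclic}. By a \emph{move} we mean either an isotopy rel boundary, or the replacement of $F$ inside an embedded blown-up ball with a small filling that has the same boundary and, up to a nonzero scalar, the same evaluation.

\begin{proposition}\label{prop:image}
The complex $[F]$ is invariant under moves and blow-ups. It satisfies $[S^1\times L]\cong\KB L$ and $[FF']\cong[F][F']$, where cobordisms and complexes are composed in the direction of $I$.
\end{proposition}
\begin{proof}
The two formulas and the invariance under blow-ups follow from Lemmas~\ref{lem:local} and~\ref{lem:blowup}. An isotopy is a product of isotopies supported in balls. So let $F'$ be obtained from $F$ by a move supported in an embedded blown-up ball $N_0$.

In the infinite cyclic cover $N_0$ lifts to disjoint copies $N_k$, $k\in\Z$. Perform the move on the lift of $F$ in those $N_k$ with $k\geq0$. The result is small, because an exceptional class either comes from some $N_k$ or is orthogonal to the homology of all of them. For large $m$ its part over $[-m,m]$ evaluates to a map $u\colon\KB L\to\KB{L'}$. Exchanging the roles of $F$ and $F'$ gives a map $v$ in the other direction.

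The filling that defines $vu$ differs from the lift of $F$ over $[-m,3m]$ by moves in $N_0,\dots,N_{2m-1}$, all of which lie in the interior of this slab. Hence $vu\doteq w^{4m}$ by Lemma~\ref{lem:local}, and likewise $uv\doteq(w')^{4m}$. Now apply \eqref{eq:cyclic}.
\end{proof}

\begin{remark}
Without blow-ups, the quantum annular map of $F$ from \cite{BPW} is the quantum Lefschetz trace of $w$. Only the restriction of $w$ to $[F]$ contributes to it, and \eqref{eq:cyclic} takes the place of the trace relation.
\end{remark}

\section{From diffeomorphisms to braids}\label{sec:braids}

In this section we construct the homomorphism from Theorem~\ref{thm:C} and compute a part of its abelianization.

\subsection{The complex of a diffeomorphism}

Choose a point $q_j$ in the interior of $U$ vertically below each $p_j$, and a disk $D_0\subset U$ containing $\mathbf q=\{q_1,\dots,q_n\}$. Tangle diagrams are drawn by forgetting the imaginary coordinate, which identifies $\mathbf q$ with $\mathbf p$.

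A \emph{skirt} is a small filling of $\cM$ that equals $\cT$ over $\Delta_1$ and $\R^2\times\mathbf q$ outside a compact set. In polar coordinates it restricts to an annular cobordism over a large annulus, and so it has a complex $[F]\in\cK(n,n)$. In products of such complexes the inner factor is written on the left.

The \emph{standard skirt} with radii $r_1,\dots,r_n$ consists of $n$ planes. The $j$th one follows $T_j$ up to radius $r_j$, descends vertically to $q_j$ over a thin annulus free of blow-ups, and then stays at $q_j$. Its complex is the unit.

\begin{proposition}\label{prop:Phi}
For each $f\in\cG$ there are a number $R$ and a complex $\Phi(f)\in\cK(n,n)$ such that
\[
 [fF]\cong\Phi(f)\,[F]
\]
for every skirt $F$ that equals $\cT$ over $\Delta_R$. Moreover, $\Phi(fg)\cong\Phi(f)\Phi(g)$, the complex $\Phi(f)$ is invertible, and it is constant along isotopies in $\cG$.
\end{proposition}
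\begin{proof}
Choose $r$ so that $f^{-1}$ carries the part of $\cM$ over $\Delta_1$ into the part over $\Delta_{r-1}$, and so that no blow-up lies over $\partial\Delta_r$. Put $R=r+1$ and $\Phi(f)=[fF_r]$, where $F_r$ is the standard skirt that reaches $\mathbf q$ at radius $r$.

Let $F$ be as in the statement. After an isotopy near radius $r$ it agrees with $F_r$ over $\Delta_r$. The rest is an annular cobordism $A$ from $\mathbf q$ to $\mathbf q$ with $[A]\cong[F]$. Isotope $A$ so that near one radial cut it lies in $\R^2\times D_0$. The complement of a neighborhood of the cut is a blown-up ball. Inside it, replace $A$ with a single coupon in $\R^2\times D_0$ that has the same evaluation. The new cobordism $A'$ lies in $\R^2\times D_0$, and we can slide it outwards as far as we like.

All these moves take place outside $\Delta_{r-1}$, so their images under $f$ are moves of skirts. Here we use that $\ev$ is intrinsic and that Proposition~\ref{prop:image} allows any embedded blown-up ball. Thus $fF$ has the same complex as $fF_r$ followed, far away, by $(v\times\id)A'$. The last cobordism is isotopic to $A'$ by an isotopy of the base. This proves the formula.

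In particular, $\Phi(f)\cong[fF]$ for every standard skirt $F$ with large radii. Then $\Phi(fg)\cong[f(gF)]\cong\Phi(f)\Phi(g)$. Since $\Phi(\id)$ is the unit, $\Phi(f)$ is invertible. Finally, an isotopy of $f$ moves $fF$ by a compactly supported isotopy of skirts.
\end{proof}

\subsection{Invertible complexes and arcs}

Recall from Appendix~\ref{app:arcs} that $\cK(n,n)$ acts on a category $\mathcal C$, in which every arc $a$ between two marked points has an object $P_a$.

\begin{lemma}\label{lem:rectify}
For an invertible $\Theta\in\cK(n,n)$ there is a unique $b\in\oBr$ such that $\Theta P_a$ is a shift of $P_{b(a)}$ for every arc $a$. If $b=1$, then the shift is the same for all arcs.
\end{lemma}
\begin{proof}
Let $a_1,\dots,a_{n-1}$ be the standard chain of arcs. The equivalence $\Theta$ preserves bigraded endomorphism algebras, so $\Theta P_{a_i}$ is a shift of $P_{a_i'}$ for some arc $a_i'$. It also preserves dimensions of morphism spaces. Hence consecutive arcs $a_i'$ share one endpoint and nothing else, while the other pairs are disjoint. Such a chain is the image of the standard one under a braid $b$.

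Replacing $\Theta$ with $\KB{b^{-1}}\Theta$ we may assume that it fixes each $P_{a_i}$ up to a shift. The object $\sigma_iX$ is a cone of the evaluation map from shifted copies of $P_{a_i}$ to $X$, and so $\Theta\sigma_iX\cong\sigma_i\Theta X$. Since braids act transitively on arcs, $\Theta$ fixes every $P_a$ up to a shift. Two objects with a nonzero morphism space are shifted equally, because this space is finite dimensional. Hence all the shifts agree. Uniqueness holds because a braid that fixes all arcs is central.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\br(f)$ be the braid that Lemma~\ref{lem:rectify} assigns to $\Phi(f)$. By Proposition~\ref{prop:Phi} this is an isotopy invariant homomorphism.

Suppose $f$ lifts a fiber preserving map, and let $F$ be a large standard skirt. Then $fF$ is the proper transform of the graph of a map from an annulus to the configuration space, constant on each boundary circle. The configuration space is aspherical, so the graph is isotopic to $S^1\times b$. Here $b$ is the image of the vertical motion from $\mathbf p$ to $\mathbf q$ under the diffeomorphism of the fiber. This is the braid corresponding to its mapping class, and $\Phi(f)\cong\KB b$ by Proposition~\ref{prop:image}.
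\end{proof}

\subsection{Linking numbers}\label{sec:linking}

We now keep track of the homological degree. We use the unnormalized bracket of a diagram, graded by the height in the cube of resolutions, and regard $[F]$ as its summand. Write $d(L,o)$ for the height of the oriented resolution of $L$ with respect to an orientation $o$.

Let $F$ be an annular cobordism without coupons, transverse to the exceptional spheres. By Lemmas~\ref{lem:local} and~\ref{lem:blowup} we may replace a neighborhood of each sphere with a coupon $z_k$. Then $w$ becomes a composition of maps of elementary cobordisms and of insertions of split links $H_k$ carrying the classes $z_k$. Up to a scalar, this composition is the same for all orientations in which $F$ is small.

The functor $\tau$ of top weight and its Lee deformation $\widetilde\tau$ are described in Appendix~\ref{app:tangles}.

\begin{lemma}\label{lem:lee}
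Let $G$ be an annular cobordism without coupons between two collections of $m$ circles, with cross-section $L$. Suppose that $G$ is small in an orientation $o$ in which all ends of $L$ point the same way, and that the infinite cyclic cover of $G$ has no closed components. Then $\tau[G]$ has nonzero homology in degree $d(L,o)$.
\end{lemma}
\begin{proof}
Project the Lee homology of the mirror image of $H_k$, in homological degree zero, to its lowest graded piece. By Appendix~\ref{app:lasagna} this functional is nonzero on the canonical generator of every balanced orientation. By duality, $z_k$ is the leading term of a Lee cycle whose coefficient at each balanced orientation is nonzero. Using these cycles we lift $w$ to a filtered endomorphism $\widetilde w$ of $\widetilde\tau\KB L$.

A matrix entry of $\widetilde w^N$ in the canonical basis is a sum over orientations of $N$ stacked copies of the opened surface. Every component of this surface meets the top or the bottom cross-section. Thus only $o$ contributes to the diagonal entry at $s_o$, and its contribution is a product of nonzero numbers. Hence $\widetilde w$ is not nilpotent on homology in degree $d(L,o)$. The filtration is finite, so $w$ is not nilpotent on the homology of $\tau\KB L$ in this degree.
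\end{proof}

Suppose the components of an $(n,n)$--tangle $L$ are colored with $1,\dots,n$, so that the only arc of color $i$ joins the two $i$th endpoints. Let $\lk_{ij}(L)$ be half the signed number of crossings between colors $i$ and $j$, and put
\[
 \ell(L)=(\ell_1,\dots,\ell_n),\qquad \ell_i=\sum_{j\neq i}\lk_{ij}(L).
\]
We write $\equiv$ for equality modulo multiples of $(1,\dots,1)$. In this sense $\ell$ is a homomorphism on $\oPBr$.

\begin{proposition}\label{prop:linking}
Suppose $f\in\cG$ preserves each $T_j$. Let $F$ be a standard skirt with large radii and $L$ a cross-section of $fF$, colored by the components of $fF$. Then $\br(f)$ is pure and $\ell(\br(f))\equiv\ell(L)$.
\end{proposition}
\begin{proof}
Let $b$ be a braid representing $\br(f)$. Append $S^1\times b^{-1}$ to $fF$, and call the result $F'$ and its cross-section $L'$. By Lemma~\ref{lem:rectify} the complex $[F']$ acts on all arc objects by a single shift, which raises the homological degree by some $d$. We have to show that $L'$ induces the trivial permutation and that $\ell(L')\equiv0$.

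Each exceptional class pairs nontrivially with at most one component of $F'$. Therefore $F'$ stays small when one component is reversed. Let $o_i$ be the orientation obtained by reversing the component that has the $i$th outer end, and suppose that it has the $j$th inner end. For a braid $c$ consider the annular cobordism
\[
 G=(\cap_k\,c^{-1})\,F'\,(c\,\cup_1),
\]
where a tangle stands for its product with $S^1$. If $p_i$ is an endpoint of $c(a_1)$ and $p_j$ is an endpoint of $c(a_k)$, then $o_i$ extends to an orientation of $G$ to which Lemma~\ref{lem:lee} applies. On the other hand, $\tau[G]$ is the complex $\tau\KB{\cap_k\,c^{-1}c\,\cup_1}$ shifted by $d$.

If $i\neq j$, we can find such $c$ with $k=3$. This is a contradiction, because $\tau$ kills $\cap_3\cup_1$. So $i=j$, and we can find such $c$ with $k=2$. Since $\cap_2\cup_1$ is the identity tangle, $\tau\KB{\cap_2\,c^{-1}c\,\cup_1}$ has one-dimensional homology. It lies at the height of the oriented resolution, by Lemma~\ref{lem:lee} for a product. Heights are additive, so comparing with $G$ we get
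\[
 d(L',o_i)=d\qquad\text{for all } i.
\]
The height of the oriented resolution counts crossings of one fixed sign. Reversing the color $i$ changes this count by $2\ell_i(L')$, up to a sign independent of $i$. Hence all the numbers $\ell_i(L')$ are equal.
\end{proof}

\section{Rigidity of planar bundles}\label{sec:rigidity}

Let $M$ be a blow-up of $B\times D^2$ at finitely many interior points, and $S\subset M$ the proper transform of a braided surface $S_\rho$. Let $E\to B$ be an orientable bundle with fiber $\Sigma$, a sphere with $n+1$ holes. Consider an embedding $\iota\colon E\to\operatorname{int}M\setminus S$ that commutes up to homotopy with the projections to $B$.

Give $B$ a metric of constant curvature and identify its universal cover with $\R^2$ by geodesic polar coordinates. Choose $U$ so thin that $B\times U$ misses $S$, the exceptional spheres, and $\iota(E)$. Trivializing the bundles over $\R^2$ identifies the universal cover of $(M,S)$ with a pair $(\cM,\cT)$ as in Theorem~\ref{thm:C}. The deck transformation $d_\gamma$ of $\gamma\in\Gamma$ belongs to $\cG$, and
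\begin{equation}\label{eq:deck}
 \br(d_\gamma)=\rho(\gamma).
\end{equation}
The embedding lifts to a proper embedding $\iota\colon\R^2\times\Sigma\to\cM$ that moves the base coordinate by a bounded distance. We call $\iota$ \emph{separating} if the complement of this lift has $n+1$ components, one adjacent to each boundary component, that contain respectively $\partial\cM,T_1,\dots,T_n$. We number the holes of $\Sigma$ accordingly with $0,1,\dots,n$. The goal of this section is the following result.

\begin{proposition}\label{prop:rigid}
If $\iota$ is separating, then the monodromy of $E$ is conjugate to $\rho$ as a homomorphism $\Gamma\to\EMod$.
\end{proposition}

\subsection{Twists along hypersurfaces}

Let $h$ be a diffeomorphism of $\Sigma$ that is the identity near the boundary. Then $\iota(\id\times h)\iota^{-1}$ extends by the identity to an element $\widehat h\in\cG$. By Theorem~\ref{thm:C} and Proposition~\ref{prop:linking} we obtain a homomorphism
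\[
 \psi\colon\Mod(\Sigma,\partial\Sigma)\cong\PBr\times\Z^n\longrightarrow\oPBr,\qquad \psi(h)=\br(\widehat h).
\]
We define $\ell$ on the source through the first factor.

\begin{lemma}\label{lem:twist}
We have $\ell\circ\psi\equiv\ell$ or $\ell\circ\psi\equiv-\ell$.
\end{lemma}
\begin{proof}
It is enough to consider the Dehn twist $h$ along a curve $c$. Let $J$ be the set of holes that $c$ separates from the hole $0$, so that $\lk_{ij}(h)$ is $1$ for $i,j\in J$ and $0$ otherwise. The hypersurface $H=\iota(\R^2\times c)$ separates $\cM$. Its inner side, the one that misses $\partial\cM$, contains $T_j$ exactly when $j\in J$.

Put $f=\widehat h$ and take a standard skirt $F=F_1\cup\dots\cup F_n$ with radii $1\ll r_1\ll\dots\ll r_n$. The plane $fF_i$ differs from $F_i$ only at bounded distance from radius $r_i$. Let $L$ be the cross-section of $fF$ over a generic ray, starting at radius $1$. Let $\Omega_j$ be the product of this ray with the vertical segment that goes up from $p_j$ to $\partial D^2$.

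Fix $i<j$. The number $\lk_{ij}(L)$ counts with signs the crossings at which color $i$ passes over color $j$. There are none near radius $r_j$, where the $i$th strand lies at $q_i$, below the support of $f$. Near radius $r_i$ the $j$th strand lies at $p_j$. Since $F_i$ misses $\Omega_j$, we get
\[
 \lk_{ij}(L)=\pm\,(fF_i-F_i)\cdot\Omega_j.
\]
The cycle $fF_i-F_i$ lies in a collar of $H$ over an annulus of large radius. There it is homologous to $m$ times the torus $\iota(\partial\Delta_{r_i}\times c)$, where $m$ is the winding number of $F_i\cap H$ about the origin of $\R^2$. The intersection number of the torus with $\Omega_j$ is the algebraic number $m'$ of times that $\Omega_j\cap H$ crosses a large circle. The two projections of $H$ to $\R^2$ are at bounded distance, so either may be used to compute $m$ and $m'$.

The part of $F_i$ that lies on the inner side of $H$ and outside $\Delta_1$ is compact. It is bounded by $F_i\cap H$ and, exactly when $i\in J$, by a circle over $\partial\Delta_1$. Hence $m=\pm1$ for $i\in J$ and $m=0$ otherwise. Likewise, away from radius $1$ the inner part of $\Omega_j$ is bounded by $\Omega_j\cap H$ and, exactly when $j\in J$, by a ray in $T_j$. Hence $m'=\pm1$ for $j\in J$ and $m'=0$ otherwise.

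If $H$ is oriented as the boundary of its inner side, none of these signs depends on $c$, $i$, or $j$. Thus $\lk_{ij}(L)=\pm\lk_{ij}(h)$ with one overall sign, and Proposition~\ref{prop:linking} finishes the proof.
\end{proof}

\subsection{Endomorphisms of pure braid groups}

The vector $\ell$ records only $n$ combinations of the $\binom n2$ linking numbers. This turns out to be enough.

\begin{lemma}\label{lem:endo}
Let $\psi\colon\PBr\to\oPBr$ be a homomorphism with $\ell\circ\psi\equiv\pm\ell$. Then $\psi$ is the quotient map followed by conjugation with an element of $\EMod$.
\end{lemma}
\begin{proof}
We use the notation from Appendix~\ref{app:braids}. The map $\mathfrak t^1\to\mathfrak t^1/\C z$ induced by $\psi$ has a unique linear lift $\Psi\colon\mathfrak t^1\to\mathfrak t^1$ with $\ell\circ\Psi=\pm\ell$, because $\ell(z)$ is a nonzero constant vector. This lift takes commuting elements to commuting elements.

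Let $\mathcal A^\circ\subset\mathcal A$ be the open set of Gaudin subalgebras on which $\ell\colon\mathfrak t^1\to\C^n$ is injective. It contains the span of the elements $\sum_{i<j\leq k}t_{ij}$, $2\leq k\leq n$, and so it is dense. The map $\Psi$ induces a morphism $\mathcal A^\circ\to\mathcal A^\circ$ that preserves the hyperplane $\ell(\mathfrak a)\subset\C^n$.

We claim that these hyperplanes form a family of dimension $n-2$. For $u\in\C^n$ with distinct coordinates put $c_i(u)=\prod_{j\neq i}(u_i-u_j)^{-1}$. The derivative of $-\log c_i$ in the direction $v$ is
\[
 \sum_{j\neq i}\frac{v_i-v_j}{u_i-u_j}
 =\ell_i\Big(\sum_{j<k}\frac{v_j-v_k}{u_j-u_k}\,t_{jk}\Big).
\]
Thus $u\mapsto c(u)$ has rank $n-1$ whenever $\mathfrak a(u)\in\mathcal A^\circ$, and its projectivization has rank at least $n-2$. Differentiating the identity $\sum c_i=0$ shows that $\ell(\mathfrak a(u))$ is the hyperplane $\sum c_i(u)x_i=0$. The claim follows.

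Since $\mathcal A$ is irreducible of dimension $n-2$, the set $\Psi(\mathcal A^\circ)$ is dense in $\mathcal A$. The image of $\Psi$ therefore contains every Gaudin subalgebra. Each $t_{ij}$ lies in one of them, so $\Psi$ is bijective. Then $\Psi(z)$ is central, hence a multiple of $z$.

Write $\PBr\cong\oPBr\times\Z$. We have shown that the restriction of $\psi$ to the first factor is bijective on $H_1(-;\C)$. It is then surjective, and so bijective, on every complexified lower central quotient. These quotients are torsion free and the group is residually nilpotent, so the restriction is injective. By the theorem of Bell and Margalit it is a conjugation. Finally, the image of the second factor centralizes $\oPBr$, and so it is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
By Lemmas~\ref{lem:twist} and~\ref{lem:endo} the homomorphism $\psi$ is onto, so it kills the center of $\Mod(\Sigma,\partial\Sigma)$. Hence there is $k\in\EMod$ with $\psi(h)=k\bar hk^{-1}$, where $\bar h\in\oPBr$ is the image of $h$.

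Let $\mu$ be the monodromy of $E$. The conjugate $d_\gamma\widehat h\,d_\gamma^{-1}$ acts fiberwise on $\R^2\times\Sigma$ and is the identity elsewhere. Since $\R^2$ is contractible, it is isotopic in $\cG$ to $\widehat{h'}$, where $h'$ is the conjugate of $h$ by the monodromy along $\gamma$. Applying $\br$ and \eqref{eq:deck} we obtain
\[
 \rho(\gamma)\,k\bar hk^{-1}\rho(\gamma)^{-1}=k\,\mu(\gamma)\bar h\mu(\gamma)^{-1}k^{-1}
\]
for all $h$. The centralizer of $\oPBr$ in $\EMod$ is trivial, so $\rho(\gamma)=k\mu(\gamma)k^{-1}$.
\end{proof}

\section{Closed manifolds}\label{sec:closed}

We now close up $Z_\rho$ in such a way that every diffeomorphism of the resulting manifolds produces a separating embedding. We write $E_\rho\subset Z_\rho$ for the exterior of $S_\rho$ taken before the blow-ups. It is a $\Sigma$--bundle over $B$ with monodromy $\rho$.

\subsection{Caps}\label{sec:caps}

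\begin{definition}
A \emph{cap} is a closed 4--manifold $A$ with a closed connected $\pi_1$--injective surface $S\subset A$ of positive genus, such that in the cover $\widehat A$ corresponding to $\pi_1(S)$
\begin{enumerate}
\item every compact set lies in a tubular neighborhood of the preferred lift of $S$, and
\item all other components of the preimage of $S$ are noncompact.
\end{enumerate}
\end{definition}

The first condition implies that $A$ is aspherical.

\begin{example}\label{ex:davis}
Every disk bundle $\nu$ over $S$ is the normal bundle in a cap. Apply the reflection group construction of Davis \cite{Da} to a flag triangulation of $\partial\nu$. (It was used in a similar way in \cite{DHHRS} to produce exotic aspherical manifolds.) The result is an open manifold $\mathcal U$, which is an increasing union of boundary connected sums of copies of $\pm\nu$, and a closed oriented manifold $A$ covered by $\mathcal U$ and containing $\nu$.

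The group $\pi_1(S)$ is a free factor of $\pi_1(\mathcal U)$. Hence $\widehat A$ is assembled from one copy of $\nu$ and copies of $\R^2\times D^2$, which gives 2). A compact subset of $\widehat A$ lies in a boundary connected sum of $\nu$ with finitely many balls, which gives 1).
\end{example}

\begin{example}\label{ex:graph}
Let $C$ be a hyperbolic surface of genus two and $u\colon S\to C$ a map with nonabelian image on $\pi_1$. Embed $S$ in $A=S\times C$ as the graph of $u$. Its self-intersection is $-2\deg u$. The cover $\widehat A$ is a bundle of hyperbolic planes with a section, which gives 1). A nontrivial element of $\pi_1(C)$ has cyclic centralizer, which gives 2).
\end{example}

The boundary of $Z_\rho$ consists of the \emph{outer} component $B\times S^1$ and of \emph{inner} components, which are circle bundles over the components of $S_\rho$. A component of degree $d$ over $B$ has self-intersection $-2d$ after the blow-ups. Choose for it a cap with self-intersection $2d$, and for $B$ a cap with self-intersection $0$. We define $X_\rho$ by gluing the exteriors of the surfaces in these caps to $Z_\rho$ with isomorphisms of circle bundles.

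When $B$ has genus at least two we can take all the caps from Example~\ref{ex:graph}. For the inner components we use the projection to $B$ followed by a map of degree $-1$, and for the outer one a map of degree $0$ that factors through a wedge of two circles. Then $X_\rho$ is a Lefschetz fibration over $B$ with fibers of genus $2n+2$ and one critical point for each blow-up. In particular, it is symplectic \cite[Theorem 10.2.18]{GS}.

\subsection{Covering spaces}

Write $X=X_\rho$ and $Z=Z_\rho$. The circle fibers of $\partial Z$ are trivial in $\pi_1(Z)=\Gamma$. Hence $\pi_1(X)$ is obtained by amalgamating $\Gamma$ with the groups $\pi_1(A)$ along the finite index subgroups $\pi_1(S)\subset\Gamma$.

Accordingly, the universal cover $\widetilde X$ is a tree of pieces glued along \emph{walls} $\R^2\times S^1$. A piece is either a copy of $\widetilde Z$ or the exterior of a family of planes in the contractible manifold $\widetilde A$. Each wall is an inner or outer boundary component of exactly one copy of $\widetilde Z$, and $\Gamma$ is the stabilizer of a \emph{base copy}.

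A finite index subgroup of $\Gamma$ preserves no other copy of $\widetilde Z$. Otherwise it would preserve two walls of a piece adjacent to the base copy. Being a closed surface group, it would act cocompactly on both, against condition 2). It follows that $\Gamma$ is the commensurator in $\pi_1(X)$ of each of its finite index subgroups.

\begin{lemma}\label{lem:gamma}
A diffeomorphism $X_\rho\to X_{\rho'}$ carries the subgroup $\Gamma$ to a conjugate of $\Gamma$.
\end{lemma}
\begin{proof}
The manifold $\widetilde Z$ is the exterior of $\cT$ in $\cM$. By the Thom isomorphism its reduced homology lies in degree two and equals $\bigoplus_j R_j$. Here $R_j$ is the lattice of combinations, with coefficient sum zero, of the exceptional spheres that meet $T_j$. The reduced homology of a piece of the other kind lies in degree one and is freely generated by its walls. The Mayer--Vietoris sequence gives
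\begin{equation}\label{eq:homology}
 H_2(\widetilde X)=\bigoplus_{Y\text{ an inner wall}}R_Y,\qquad H_3(\widetilde X)=0.
\end{equation}
The intersection form is negative definite. Its vectors of square $-2$ form a root system, the irreducible components of which span the lattices $R_Y$. Hence a lift of the diffeomorphism matches the lattices $R_Y$, and so the stabilizers of inner walls. Now pass to commensurators.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $\Gamma_0\subset\Gamma$ be a finite index subgroup with $\rho(\Gamma_0)\subset\PBr$. Then $\widetilde X/\Gamma_0$ has exactly $n+1$ ends, one beyond each wall of the base copy.
\end{lemma}
\begin{proof}
There is at least one end beyond each of these walls. By \eqref{eq:homology} and the spectral sequence of the covering, $H_3(\widetilde X/\Gamma_0)\cong H_1(\Gamma_0;H_2(\widetilde X))$. By Shapiro's Lemma this is the sum of the groups $H_1(\Lambda_Y;R_Y)$ over the orbits of inner walls, where $\Lambda_Y\subset\Gamma_0$ is the stabilizer of $Y$.

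Since $R_Y$ is the kernel of the augmentation of a free $\Z[\Lambda_Y]$--module, $H_1(\Lambda_Y;R_Y)\cong H_2(\Lambda_Y;\Z)$. This group is $\Z$ for the $n$ inner walls of the base copy. It vanishes for the others, the stabilizers of which have infinite index. By Poincar\'e duality $H^1_c(\widetilde X/\Gamma_0)$ has rank $n$, so there are at most $n+1$ ends.
\end{proof}

The cover $\widehat X=\widetilde X/\Gamma$ is again a tree of pieces, with $Z$ at its root.

\begin{lemma}\label{lem:embed}
Let $K\subset\widehat X$ be a compact connected submanifold containing $Z$. Then $K$ embeds into the union of $Z$ with blown-up collars of its boundary components. The embedding is the identity on $Z$, takes the part beyond each wall of $Z$ into the corresponding collar, and commutes with the maps of fundamental groups to $\Gamma$.
\end{lemma}
\begin{proof}
A wall $Y$ of $\widehat X$ is a circle bundle over a surface $S_Y$. We show that a compact subset of the part beyond $Y$ embeds rel $Y$ into a blow-up of the disk bundle bounded by $Y$. If the first piece $W$ beyond $Y$ comes from a cap, we show that it even embeds into a blown-up collar of $Y$.

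We use induction on the number of pieces that the subset meets. By the inductive hypothesis we may replace whatever lies beyond the other walls of $W$ with blown-up disk bundles.

Suppose that $W$ comes from a cap $A$. Up to blow-ups, we obtain the exterior of $S_Y$ in the cover of $A$ corresponding to $\pi_1(S_Y)$. By condition 1) its compact subsets lie in a collar of $Y$, and a collar embeds into the disk bundle.

Suppose that $W$ covers $Z$. We obtain the exterior of a section in a blown-up sphere bundle over $S_Y$. Blowing down the fiber components that miss the section shows that this is a blown-up disk bundle.

Each step commutes with the maps of fundamental groups to $\pi_1(S_Y)\subset\Gamma$, which gives the last claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $h\colon X_\rho\to X_{\rho'}$ be a diffeomorphism. By Lemma~\ref{lem:gamma} it lifts to a diffeomorphism $\widehat h\colon\widehat X_\rho\to\widehat X_{\rho'}$, which induces an automorphism $\phi$ of $\Gamma$. Realize $\phi$ by a diffeomorphism of $B$ and compose the projection of $E_\rho$ with it. The monodromy of $E_\rho$ is then $\rho\circ\phi^{-1}$.

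Choose a compact connected 4--dimensional submanifold $K\subset\widehat X_{\rho'}$ that contains $Z_{\rho'}$ and $\widehat h(Z_\rho)$ in its interior and has no bounded complementary components. Lemma~\ref{lem:embed} gives an embedding $j$ of $K$ into a blow-up $M$ of $B\times D^2$, disjoint from $\partial M$ and from the proper transform $S$ of $S_{\rho'}$. The restriction $\iota$ of $j\circ\widehat h$ to $E_\rho$ commutes up to homotopy with the projections to $B$. By Proposition~\ref{prop:rigid} it remains to check that $\iota$ is separating.

For that pass to a finite cover of $B$ over which both monodromies are pure, and keep the notation. By Lemma~\ref{lem:ends} the complement of $K$ has exactly $n+1$ components. They lie beyond distinct boundary components of $Z_{\rho'}$, and also beyond distinct boundary components of $\widehat h(E_\rho)$.

Every closed hypersurface in $M$ separates, because $H_3(M;\Z/2)=0$. Thus the complement of $\iota(E_\rho)$ has one component for each boundary component of $E_\rho$. It contains the image of the part of $K$ that lies beyond this boundary component. Now start at a component of $S\cup\partial M$ and walk through the corresponding collar until reaching $j(K)$. We arrive at the image of a point in the frontier of one of the $n+1$ complementary components of $K$, and different starting components lead to different ones. Hence the $n+1$ components of $S\cup\partial M$ lie in distinct components of $M\setminus\iota(E_\rho)$. This persists in the universal cover, so $\iota$ is separating.

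For a diffeomorphism between the interiors of $Z_\rho$ and $Z_{\rho'}$, we take as $\iota$ its restriction to a copy of $E_\rho$ pushed into the interior. It is separating, because in the same finite cover $E_\rho$ separates the $n+1$ ends from each other. \qed

\section{Applications to link surgery}\label{sec:surgery}

Fix a nonseparating simple closed curve $c\subset B$, and for $\beta\in\Br$ put $\rho_\beta(\gamma)=\beta^{\gamma\cdot c}$. Choose $\beta_0\in\mathcal B$ and caps for $\rho_{\beta_0}$. Every $\beta\in\mathcal B$ has the form $\delta\beta_0$, where $\delta$ can be regarded as an element of the commutator subgroup of $\Mod(\Sigma,\partial\Sigma)$. Cut $X_{\rho_{\beta_0}}$ along $c\times\Sigma\subset E_{\rho_{\beta_0}}$ and reglue with $\id\times\delta$. This gives a manifold of the form $X_{\rho_\beta}$, which we call $X_\beta$.

The complement $Q$ of $E_{\rho_\beta}$ in $X_\beta$ does not depend on $\beta$. When $B$ is a torus, we use the caps from Example~\ref{ex:davis}. Then $E_{\rho_\beta}=S^1\times E(L_\beta)$, so that $X_\beta$ is a link surgery manifold. For higher genus we use the caps from Example~\ref{ex:graph} and obtain the symplectic family.

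\subsection{Homeomorphisms}

We need the following case of \cite[Theorem 1.10]{CP}. Let $V$ be a compact 4--manifold with $\pi_1(V)=\Z$. Suppose that $\partial V$ is connected, that $\pi_1(\partial V)\to\Z$ is onto, and that the Alexander module $H_1(\partial V;\Z[t^{\pm1}])$ is torsion. Then an orientation preserving homeomorphism of $\partial V$ that commutes with the map to $\Z$ and acts trivially on the Alexander module extends to a homeomorphism of $V$.

\begin{proposition}\label{prop:homeo}
The manifolds $Z_{\rho_\beta}$, $\beta\in\mathcal B$, are homeomorphic rel boundary.
\end{proposition}
\begin{proof}
Let $V\subset Z_{\rho_{\beta_0}}$ be the part over an annulus $S^1\times I\subset B$ that has $c$ as one of its boundary circles and contains one of the two singular fibers. Each of the $n$ sheets over this annulus is blown up, so $\pi_1(V)=\Z$. The boundary of $V$ fibers over $S^1$, with fiber the double of $\Sigma$. Hence its Alexander module is the first homology of the double, which is a torsion module.

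Consider the diffeomorphism of $\partial V$ that is $\id\times\delta$ on $c\times\Sigma$ and the identity elsewhere. Curves in $\Sigma$ have zero algebraic intersection, so the twists along them act on the homology of the double by commuting transvections. Thus $\delta$ acts trivially, and the diffeomorphism extends to a homeomorphism of $V$. Together with the identity outside $V$, it undoes the regluing.
\end{proof}

The homeomorphisms extend over the caps. They also extend over neighborhoods of the surfaces, so that the blown-up surfaces $S_{\rho_\beta}$ are all topologically equivalent.

\subsection{Proof of Theorem~\ref{thm:A}}

Part 1) follows from Proposition~\ref{prop:homeo}. Suppose that $X_\beta$ and $X_{\beta'}$ are diffeomorphic. By Theorem~\ref{thm:B} the cyclic subgroups of $\EMod$ generated by $\beta$ and $\beta'$ are conjugate. If they are infinite, then $\beta'$ is conjugate to $\beta^{\pm1}$.

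If they are finite, each of the two braids is conjugate in $\Br$ to a power of $\sigma_1\cdots\sigma_{n-1}$ or of $\sigma_1^2\sigma_2\cdots\sigma_{n-1}$. Such a power is determined by its exponent sum, which is constant on $\mathcal B$. So in this case $\beta$ and $\beta'$ are conjugate. Since $E(L_\beta)$ is the mapping torus of $\beta$ acting on $\Sigma$, part 2) follows.

Assume finally that $\mathcal B$ contains $\sigma_1\cdots\sigma_{n-1}$. The outer puncture is the only one fixed by $\beta$ and $\beta'$, so the conjugating element fixes it. Therefore $\beta'$ is conjugate in $\Br$ to $\theta^k\beta^{\pm1}$ or to $\theta^k\bar\beta^{\pm1}$, where $\theta$ is the full twist and $\bar\beta$ is the mirror image of $\beta$. Comparing exponent sums we get
\[
 n-1=kn(n-1)\pm(n-1),
\]
which forces $k=0$ and the positive sign. Hence $\beta'$ is conjugate to $\beta$ or to $\bar\beta^{-1}$. The latter is $\beta$ read backwards. Its closure is obtained from $\widehat\beta$ by a rotation that preserves the axis and reverses its orientation. This proves part 3). \qed

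\appendix
\section{Background survey}

We state here the results on link homology and braid groups that are used above.

\subsection{Complexes of tangles}\label{app:tangles}

Following the lasagna literature, $\Kh(L)$ denotes Khovanov's original homology of the mirror image of $L$. We grade it so that a cobordism $F$ has bidegree $(0,\chi(F))$. The strictly functorial $\mathfrak{gl}_2$ theory agrees with Bar-Natan's up to signs of cobordism maps \cite{BHPW}, which play no role here.

Let $\cK(m,n)$ be the bounded homotopy category of complexes of flat $(m,n)$--tangles and dotted cobordisms \cite{BN}. It is the homotopy category of finitely generated graded projective modules over an arc algebra. Hence it has split idempotents and finite dimensional total morphism spaces. The bigraded space of morphisms $\KB{L_0}\to\KB{L_1}$ is, up to a shift, the homology of the link obtained by gluing $L_1$ to the reflection of $L_0$. Under this identification vertical and horizontal compositions correspond to gluing surfaces in 4--balls.

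The functor $\tau$ on $\cK(m,m)$ is the top weight component of the Chen--Khovanov functor \cite{CK}. It sends the identity tangle to $\C$ and kills turnbacks as well as dots on through strands. In Lee's deformation two dots equal $1$, and $\tau$ deforms to a functor $\widetilde\tau$ that sends a dot on the $i$th through strand to $(-1)^i$. The complex $\widetilde\tau\KB L$ is filtered, with associated graded complex $\tau\KB L$.

The homology of $\widetilde\tau\KB L$ has a canonical basis $s_o$, indexed by the orientations of $L$ in which all ends point in one fixed direction, and $s_o$ lies in degree $d(L,o)$. An elementary cobordism sends $s_o$ to a combination, with nonzero coefficients, of those $s_{o'}$ for which $o$ and $o'$ extend to an orientation of the cobordism \cite{Ra,BNM}.

\subsection{Skein lasagna modules}\label{app:lasagna}

A \emph{filling} of a 4--manifold $X$ is a properly embedded oriented surface in the complement of finitely many balls, called \emph{coupons}. Each coupon is labeled with a homogeneous element of the homology of the link on its boundary. Coupons can be shrunk at will, and framings are suppressed. Fillings with boundary $L$ and homology class $\alpha$ span the bigraded skein lasagna module $\cS(X;L;\alpha)$, and $\cS(B^4;L)=\Kh(L)$ \cite{MWW}. Disjoint union of fillings induces a graded isomorphism \cite{MN}
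\[
 \cS(X_1;L_1;\alpha_1)\otimes\cS(X_2;L_2;\alpha_2)\cong\cS(X_1\#X_2;L_1\sqcup L_2;\alpha_1+\alpha_2).
\]

The boundary $H_k$ of $k$ fibers of $B^4\#\CPb$ is a $(k,k)$ torus link. Call its orientation \emph{balanced} if the numbers of fibers of the two signs differ by at most one. For such an orientation the homology of the mirror image of $H_k$ vanishes for $h>0$, as well as for $h=0$ and $j<-k$. In bidegree $(0,-k)$ it is a line, with a generator $y_k$. The canonical Lee generator of every balanced orientation has filtration degree exactly $-k$. These facts are due to Ren \cite[Theorems 1.1 and 2.1, Corollary 2.2]{Re}.

For $\alpha\in\{0,\pm1\}$ the space $\cS(\CPb;\alpha)$ is connected. For each $k\equiv\alpha\pmod 2$ its part of bidegree $(0,0)$ is spanned by $k$ fibers capped with the coupon $y_k$. For $k=0$ and $k=1$ these fillings are the empty one and the dotted projective line. See \cite[Sections 1.4 and 1.6]{RW} for the computation in homological degree zero. The vanishing for $h>0$ and the description of the generators follow from \cite[Theorem 2.1]{Re} and the 2--handle formula of \cite{MN}.

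\subsection{Arcs and spherical objects}\label{app:arcs}

In weight $n-2$ the Chen--Khovanov algebra on $n$ points is the Khovanov--Seidel algebra \cite{CK,AGW}. The cups $\cup_1,\dots,\cup_{n-1}$ define projective modules, the endomorphisms of which form the zigzag algebra of type $A_{n-1}$. Let $\mathcal C$ be the bounded homotopy category generated by their shifts. The category $\cK(n,n)$ acts on $\mathcal C$ by exact functors, and $\sigma_i$ acts, up to a shift and the choice of convention, as the spherical twist along the $i$th module. For a complex $X$ of flat $(n,n-2)$--tangles, $\tau(\cap_kX)$ depends only on the image of $X$ in $\mathcal C$.

Khovanov and Seidel \cite{KS} assign to an arc $a$ between distinct marked points an object $P_a\in\mathcal C$, defined up to a shift, which determines $a$ up to isotopy. The standard arcs give the cups, and $bP_a\cong P_{b(a)}$ for a braid $b$. The total dimension of the space of morphisms from $P_a$ to $P_{a'}$ is twice the geometric intersection number, in which a common endpoint counts $\frac12$.

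Every object with the same bigraded endomorphism algebra as $P_{a_1}$ is a shift of some $P_a$. After collapsing the two gradings, this is the transitivity of the braid group on spherical objects in the 2--Calabi--Yau category of type $A$ \cite{IUU,BDL}. The bigraded statement follows, because an isomorphism between collapsed indecomposable objects has an invertible homogeneous component.

\subsection{Pure braid groups}\label{app:braids}

The group $\PBr$ is residually nilpotent with torsion free lower central quotients \cite{FR}. Its complexified graded Lie algebra is the Kohno--Drinfeld algebra $\mathfrak t$ \cite{Ko}. The part $\mathfrak t^1=H_1(\PBr;\C)$ has a basis $t_{ij}$ dual to the linking numbers, and its central elements are the multiples of $z=\sum_{i<j}t_{ij}$.

Abelian subalgebras of dimension $n-1$ contained in $\mathfrak t^1$ are called \emph{Gaudin subalgebras}. Aguirre, Felder, and Veselov \cite{AFV} proved that they form a variety $\mathcal A$ isomorphic to $\overline M_{0,n+1}$. In particular, $\mathcal A$ is irreducible of dimension $n-2$. A dense subset is formed by the subalgebras
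\[
 \mathfrak a(u)=\Big\{\sum_{i<j}\frac{v_i-v_j}{u_i-u_j}\,t_{ij}\ \Big|\ v\in\C^n\Big\},
\]
where $u\in\C^n$ has distinct coordinates.

Bell and Margalit \cite{BM} proved that for $n+1\geq5$ every injective homomorphism from a finite index subgroup of $\EMod$ to $\EMod$ is the conjugation by a unique element. In particular, such subgroups have trivial centralizers.

\end{document}
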